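\documentclass{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\begin{document}

\title[Zeros of $C$-finite functions of several variables]{A uniform bound for the zeros of $C$-finite functions of several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the solutions $x\in\Z^n$ of polynomial-exponential equations
\[P_1(x)\alpha_1^x+P_2(x)\alpha_2^x+\dots+P_k(x)\alpha_k^x=0\]
over a field of characteristic zero. Laurent proved that the nondegenerate
solutions are finite in number. Schlickewei and Schmidt bounded that number in
terms of $n$, $k$, the degrees of the $P_i$, and the degree of a number field
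containing the data. We show that the field can be dropped from this list, and
that the data need not be algebraic. This was known for one variable, for
constant $P_i$, and for the equation $\alpha^x=Q(x)$. The main step is to prove
that a fixed proportion of the solutions always comes from a number field of
bounded degree. As applications we obtain a uniform theorem of Mordell--Lang type
for products of additive and multiplicative groups, and uniform bounds for the
common values of two $C$-finite sequences.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
The main theorem of Schlickewei and Schmidt \cite{ss} has the following special
case.
\begin{quotation}
{\small Let $a_1,\dots,a_n$ be multiplicatively independent elements of a number
field of degree $d$, and let $P$ and $Q$ be polynomials over that field. Then the
number of integer solutions of
\[P(x_1,\dots,x_n)\,a_1^{x_1}\cdots a_n^{x_n}=Q(x_1,\dots,x_n)\neq 0\]
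is bounded in terms of $n$, $\deg P$, $\deg Q$, and $d$.}
\end{quotation}
Interpolation shows that such a bound has to involve the number of variables and
the degrees of the polynomials. There is no comparable reason for the presence of
$d$. Our aim here is to remove it, from this statement and from the general
theorem behind it.

Let $K$ be a field of characteristic zero. We lose nothing by taking $K$ to be
algebraically closed, so that it contains $\Qbar$. For
$\alpha=(a_1,\dots,a_n)\in(K^*)^n$ and $x\in\Z^n$ we write
$\alpha^x=a_1^{x_1}\cdots a_n^{x_n}$, and we multiply and divide such vectors
$\alpha$ coordinatewise. Our functions have the form
\begin{equation}\label{eq:f}
f(x)=\sum_{i=1}^kP_i(x)\alpha_i^x,
\end{equation}
where $\alpha_i\in(K^*)^n$, and $P_i\in K[X_1,\dots,X_n]$ has total degree at
most $\delta_i\ge0$. When $n=1$ these are the $C$-finite sequences, i.e., the
solutions of linear recurrences with constant coefficients. For larger $n$ they
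include all sums of products of $C$-finite sequences evaluated at integer linear
forms, such as the summands treated by Greene and Wilf \cite{gw}. We measure the
size of (\ref{eq:f}) by
\[B=\max\left\{n,\ \sum_{i=1}^k\binom{n+\delta_i}{n}\right\}.\]

A zero of $f$ may be the result of several smaller cancellations, and the zeros
are sorted accordingly. Let $\cP$ be a partition of $\{1,\dots,k\}$, and write
$i\sim j$ if $i$ and $j$ lie in the same block. Let $S(\cP)$ be the set of
$x\in\Z^n$ such that
\begin{equation}\label{eq:sys}
\sum_{i\in\pi}P_i(x)\alpha_i^x=0\qquad\text{for every block $\pi$ of $\cP$},
\end{equation}
while no nonempty proper subsum of any of the sums (\ref{eq:sys}) vanishes. Every
zero of $f$ belongs to at least one set $S(\cP)$, and there are at most $k^k$ of
these sets. Put
\[G(\cP)=\{z\in\Z^n:\ \alpha_i^z=\alpha_j^z\ \text{ whenever }i\sim j\}.\]

Laurent \cite{la} proved that $S(\cP)$ is finite if $G(\cP)=\{0\}$. In that case
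Schlickewei and Schmidt \cite{ss} showed that $|S(\cP)|\le2^{35B^3}d^{6B^2}$,
provided that all of the data lie in a number field of degree $d$. Bounds that
are free of $d$ have been found in three cases:
\begin{itemize}
\item for constant $P_i$, by Evertse, Schlickewei and Schmidt \cite{ess};
\item for $n=1$, by Schmidt \cite{s1}, with an improvement by Amoroso and Viada
\cite{av2};
\item for the equation $\alpha^x=Q(x)$, by Corvaja, Schmidt and Zannier
\cite{csz}.
\end{itemize}
Whether such a bound exists in general has, to our knowledge, remained open.
Accounts of the subject can be found in \cite{s2} and \cite[Chapter 10]{eg}. Our
first theorem answers the question.

\begin{theorem}\label{th:main}
If $G(\cP)=\{0\}$, then
\[|S(\cP)|\le\exp\left(k^{12B}\right).\]
More generally, suppose that $P_i(X+z)=P_i(X)$ for all $i$ and all $z\in G(\cP)$.
Then $S(\cP)$ is a union of at most $\exp(k^{12B})$ cosets of $G(\cP)$.
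\end{theorem}

There is also a geometric version. Consider the group $K^p\times(K^*)^q$, which
is additive in its first $p$ coordinates and multiplicative in the others. For a
subvariety $V$, let $V^\circ$ be what is left of $V$ after we delete all
translates of subtori of positive dimension that are contained in $V$. The
\emph{rank} of a subgroup $\Gamma$ is the dimension of $\Gamma\otimes\Q$.

\begin{theorem}\label{th:ml}
Let $q,\delta\ge1$, and let $V\subseteq K^p\times(K^*)^q$ be defined by
polynomials of total degree at most $\delta$. Let $\Gamma$ be a subgroup of
finite rank $r$ that meets $K^p\times\{1\}$ only in the identity. Then
\[|V^\circ\cap\Gamma|\le\exp\left(N^{13N}\right),\qquad\text{where }\
N=\binom{r+2q+\delta}{\delta}.\]
\end{theorem}

The group $\Gamma$ need not be finitely generated. For $p=0$ the existence of
such a bound is the uniform Mordell--Lang theorem for tori \cite{ess,re}. That
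theorem has recently been extended to semiabelian varieties \cite{hly}, a class
of groups in which additive factors are not allowed.

Both results rest on the following one, which needs no hypothesis on $G(\cP)$.
For $k\ge2$ we put
\begin{equation}\label{eq:D}
m=k^B,\qquad D=(8m)^{9m^5}.
\end{equation}

\begin{theorem}\label{th:desc}
Let $k\ge2$. Every finite set $S\subseteq S(\cP)$ has a subset $S'$, with
$|S'|\ge D^{-4B^4}|S|$, such that the numbers
\[(\alpha_i/\alpha_j)^{x-x'}\qquad(i\sim j;\ x,x'\in S')\]
are algebraic and generate a field of degree at most $D^{B^2}$ over $\Q$.
\end{theorem}

Our route to Theorem \ref{th:desc} resembles the one by which Greene and Wilf decide
whether their closed forms are unique \cite[Sections 2 and 5]{gw}. They expand a
polynomial in $C$-finite sequences into a finite list of monomials in the roots.
They observe that a linear relation forces two formally distinct monomials to be
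equal as numbers. They then examine such a coincidence by applying field
automorphisms to it. Our proof has three similar steps. Our polynomial is a
determinant whose rows are conjugates of the given equation. It is known to
vanish only on $S$, so the linear independence of exponentials has to be replaced
by a theorem on unit equations. Finally, in place of one well chosen
automorphism, we use all of them and count.

The device of eliminating the polynomial coefficients by a determinant of
conjugates is due to Schmidt \cite{s1}, and his treatment of one variable is the
closest ancestor of Lemma \ref{lem:key} below. What we add is the averaging over
automorphisms and pairs of solutions, and the repetition of the argument over a
growing ground field. Neither of these is sensitive to the number of variables.

Section 2 proves Theorem \ref{th:desc} for algebraic data, and Section 3 looks at
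that proof in some small cases. In Section 4 we pass to arbitrary fields and
deduce Theorem \ref{th:main}. Theorem \ref{th:ml} is proved in Section 5, and
Section 6 gives applications to $C$-finite sequences. Two results from the
literature are used without proof; they are stated as Theorems \ref{th:av} and
\ref{th:ss}.

\section{Proofs in the case of algebraic data}
Throughout this section $k\ge2$, so that $B\ge2$, $m\ge4$, and $n\le B\le m$. We
begin with the theorem on unit equations of \cite{ess}, in the sharper form due
to Amoroso and Viada \cite[Theorem 6.2]{av1}.

\begin{theorem}\label{th:av}
Let $b_1,\dots,b_j\in K^*$, and let $\Gamma$ be a subgroup of $(K^*)^j$ of finite
rank $r$. The equation $b_1w_1+\dots+b_jw_j=1$ has at most
$(8j)^{4j^4(j+r+1)}$ solutions $w\in\Gamma$ for which no nonempty subsum of the
left side vanishes.
\end{theorem}

We will use it in the following form. Put $U=(8m)^{8m^5}$.

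\begin{lemma}\label{lem:classes}
Consider an equation $\sum_\nu b_\nu\eta_\nu^x=0$ with at least one and at most
$m$ terms, where $b_\nu\in K^*$ and $\eta_\nu\in(K^*)^n$. Its solutions
$x\in\Z^n$ can be divided into at most $U$ classes, in such a way that for each
class there are indices $\nu\ne\nu'$ with
\[(\eta_\nu/\eta_{\nu'})^{x-x'}=1\qquad\text{for all $x,x'$ in the class.}\]
\end{lemma}

\noindent{\bf Proof: }For each solution choose a minimal nonempty vanishing
subsum. It has at least two terms. After division by one of them, it becomes a
solution of the kind counted in Theorem \ref{th:av}, with $j\le m-1$ and in a
group of rank at most $n$. Put two solutions in the same class if they give the
same subsum and the same ratios between its terms. The number of classes is at
most $2^m(8m)^{4(m-1)^4(m+n)}\le U$. $\Box$

\medskip
The next lemma is the heart of the paper. We write $\deg_F\xi$ for the degree of
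an algebraic number $\xi$ over a number field $F$. Note that the constant $D$
does not depend on $F$.

\begin{lemma}\label{lem:key}
Let $F$ be a number field and let $2\le\kappa\le k$. Let $L_1,\dots,L_\kappa$ be
linear forms in at most $B$ variables with algebraic coefficients, and let
$\gamma_1,\dots,\gamma_\kappa\in(\Qbar^*)^n$. Let $S\subset\Z^n$ be finite and
nonempty. Suppose that for each $x\in S$ there is a vector $y$ with entries in
$F$ such that
\begin{equation}\label{eq:lin}
\sum_{c=1}^\kappa L_c(y)\gamma_c^x=0,\qquad\text{and the $L_c(y)$ are not all zero.}
\end{equation}
Then there are indices $c\ne c'$ and a point $x_0\in S$ such that
\[\deg_F\,(\gamma_c/\gamma_{c'})^{x-x_0}\le D\]
for at least $|S|/D$ points $x\in S$.
\end{lemma}

\noindent{\bf Proof: }Let $\Omega$ be a finite Galois extension of $F$ that
contains the coefficients of the $L_c$ and the coordinates of the $\gamma_c$. Its
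Galois group $\cG$ acts on linear forms through their coefficients. Let $W$ be
the vector space over $\Omega$ spanned by all of the forms $\sigma L_c$, where
$\sigma\in\cG$ and $1\le c\le\kappa$. Put $s=\dim W$, so that $1\le s\le B$. We
fix a basis of $W$, and use it to define the determinant of $s$ elements of $W$.

Our first step is to eliminate $y$. Let $x\in S$, and let $y$ be as in
(\ref{eq:lin}). Every $\sigma\in\cG$ fixes $y$, so each of the forms
\[\Phi_\sigma=\sum_{c=1}^\kappa\sigma(\gamma_c)^x\,\sigma L_c\ \in W\]
vanishes at $y$. The elements of $W$ that vanish at $y$ make up a proper
subspace, since it omits some $L_c$. Hence
$\det(\Phi_{\sigma_1},\dots,\Phi_{\sigma_s})=0$ for every tuple
$(\sigma_1,\dots,\sigma_s)\in\cG^s$. Expanding by multilinearity, we find that
every $x\in S$ satisfies
\begin{equation}\label{eq:det}
\sum_{1\le c_1,\dots,c_s\le\kappa}\det(\sigma_1L_{c_1},\dots,\sigma_sL_{c_s})\,
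\bigl(\sigma_1(\gamma_{c_1})\cdots\sigma_s(\gamma_{c_s})\bigr)^x=0.
\end{equation}
This equation has $\kappa^s\le m$ terms, and its coefficients do not depend on
$x$. Call the tuple $(\sigma_1,\dots,\sigma_s)$ \emph{good} if at least one of
these coefficients is nonzero.

We claim that there are at least $(|\cG|/s)^s$ good tuples. For a proper subspace
$W'$ of $W$, let $\cT(W')$ be the set of $\sigma\in\cG$ such that
$\sigma L_c\notin W'$ for some $c$. Choose a basis of $W$ of the form
$\tau_1L_{e_1},\dots,\tau_sL_{e_s}$. Each $\sigma\in\cG$ acts on $W$ as a
semilinear bijection, so it carries this basis to another basis, which cannot lie
in $W'$. Thus $\sigma\tau_l\in\cT(W')$ for some $l$. The $s$ sets
$\cT(W')\tau_l^{-1}$ therefore cover $\cG$, and so $|\cT(W')|\ge|\cG|/s$. Now
build a tuple one entry at a time. At stage $l$, let $W'$ be the span of
$\sigma_1L_{c_1},\dots,\sigma_{l-1}L_{c_{l-1}}$, take any $\sigma_l\in\cT(W')$,
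and let $c_l$ be the least index with $\sigma_lL_{c_l}\notin W'$. Every tuple so
obtained is good, and the claim follows.

For a good tuple we apply Lemma \ref{lem:classes} to the nonzero terms of
(\ref{eq:det}). It divides $S$ into at most $U$ classes. By the Cauchy--Schwarz
inequality, at least $|S|^2/U$ ordered pairs $(x,x')$ have both members in the
same class. For each such pair there are two different sequences
$(c_1,\dots,c_s)$ and $(c_1',\dots,c_s')$ for which
\begin{equation}\label{eq:coinc}
\prod_{l=1}^s\sigma_l\left((\gamma_{c_l}/\gamma_{c_l'})^{x-x'}\right)=1.
\end{equation}
There are at most $m^2$ choices for the two sequences. Hence we can fix them so
that (\ref{eq:coinc}) holds for at least
\begin{equation}\label{eq:count}
\frac{|\cG|^s\,|S|^2}{s^s\,m^2\,U}\ \ge\ \frac{2\,|\cG|^s\,|S|^2}{D}
\end{equation}
choices of $(\sigma_1,\dots,\sigma_s,x,x')\in\cG^s\times S^2$. Here we have used
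$2s^sm^2\le2m^{m+2}\le(8m)^{m^5}$.

It remains to count the solutions of (\ref{eq:coinc}) in the other order. Choose
$l$ with $c_l\ne c_l'$, and put $\beta=\gamma_{c_l}/\gamma_{c_l'}$. Once $x$,
$x'$, and all of the automorphisms except $\sigma_l$ have been given, equation
(\ref{eq:coinc}) prescribes the value of $\sigma_l(\beta^{x-x'})$. At most
$|\cG|/\deg_F\beta^{x-x'}$ automorphisms give that value. Comparison with
(\ref{eq:count}) yields
\[\sum_{x,x'\in S}\frac1{\deg_F\beta^{x-x'}}\ \ge\ \frac{2|S|^2}{D}.\]
So there is an $x_0\in S$ with $\sum_{x\in S}1/\deg_F\beta^{x-x_0}\ge2|S|/D$. The
terms in which the degree exceeds $D$ contribute at most $|S|/D$ to this sum, and
each of the others contributes at most $1$. There must therefore be at least
$|S|/D$ of the latter. $\Box$

\medskip
Lemma \ref{lem:key} gives many numbers of small degree, but they might generate
different fields. They do, however, lie in a multiplicative group with $n$
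generators, and this allows us to bring many of them into one field.

\begin{lemma}\label{lem:field}
Let $F$ be a number field of degree $d$, and let $\beta\in(\Qbar^*)^n$. Let
$Z\subset\Z^n$ be a finite set such that $\deg_F\beta^z\le D$ for all $z\in Z$.
Then there are an extension $F'$ of $F$ with $[F':F]\le D^n$, and a subset
$Z'\subseteq Z$ with
\[|Z'|\ge\frac{|Z|}{(2d^2D^{2n+3})^{n+1}},\]
such that $\beta^{z-z'}\in F'$ for all $z,z'\in Z'$.
\end{lemma}

\noindent{\bf Proof: }Let $\Lambda$ be the group generated by $Z$. Choose a
maximal linearly independent subset $z_1,\dots,z_r$ of $Z$, and put
$F'=F(\beta^{z_1},\dots,\beta^{z_r})$. Then $[F':F]\le D^n$, and
$\Lambda'=\{z\in\Lambda:\beta^z\in F'\}$ has finite index in $\Lambda$.

Let $z\in Z$, and put $\xi=\beta^z$ and $e=[F'(\xi):F']\le D$. Some power of
$\xi$ lies in $F'$, so each conjugate of $\xi$ over $F'$ is $\xi$ times a root of
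unity. The norm of $\xi$ from $F'(\xi)$ to $F'$ is therefore $\zeta\xi^e$, where
$\zeta$ is a root of unity, and $\zeta$ lies in $F'(\xi)$. That field has degree
at most $dD^{n+1}$ over $\Q$. Euler's function satisfies
$\varphi(w)\ge\sqrt{w/2}$, so the order $w$ of $\zeta$ is at most $2d^2D^{2n+2}$.
Since $\xi^{ew}\in F'$, the image of $z$ in $\Lambda/\Lambda'$ has order at most
$R=2d^2D^{2n+3}$.

The finite abelian group $\Lambda/\Lambda'$ can be generated by $n$ elements, so
it has at most $j^n$ elements of order $j$. Thus $Z$ meets at most
$\sum_{j\le R}j^n\le R^{n+1}$ cosets of $\Lambda'$. We take for $Z'$ the largest
of these intersections. $\Box$

\medskip
We can now prove Theorem \ref{th:desc} when the coefficients of the $P_i$ and the
coordinates of the $\alpha_i$ are algebraic. Assume that $S$ is nonempty. Consider
triples $(\cQ,F,S_1)$, where $\cQ$ is a partition that refines $\cP$, $F$ is a
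number field, and $S_1$ is a nonempty subset of $S$, such that
\begin{equation}\label{eq:inv}
(\alpha_i/\alpha_j)^{x-x'}\in F\quad\text{if $x,x'\in S_1$ and $i,j$ lie in one block of $\cQ$.}
\end{equation}
We start with the partition into singletons, $F=\Q$, and $S_1=S$. As long as
$\cQ\ne\cP$, we will merge two blocks of $\cQ$.

Let $\pi$ be a block of $\cP$ that is a union of $\kappa\ge2$ blocks
$\pi_1,\dots,\pi_\kappa$ of $\cQ$. Fix a point $x_1\in S_1$, and let $\gamma_c$ be
one of the $\alpha_i$ with $i\in\pi_c$. For $x\in S_1$, let $y(x)$ be the vector
whose entries are
\[y_{i,\mu}(x)=x^\mu\,(\alpha_i/\gamma_c)^{x-x_1}\qquad
(1\le c\le\kappa;\ i\in\pi_c;\ |\mu|\le\delta_i),\]
where $x^\mu$ runs through the monomials of total degree $|\mu|\le\delta_i$ in the
coordinates of $x$. There are at most $B$ entries, and by (\ref{eq:inv}) they lie
in $F$. Write $P_i(X)=\sum_\mu p_{i,\mu}X^\mu$, and define
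\[L_c(y)=\sum_{i\in\pi_c}\sum_{|\mu|\le\delta_i}p_{i,\mu}\,(\alpha_i/\gamma_c)^{x_1}\,y_{i,\mu}.\]
Then
\[L_c(y(x))\,\gamma_c^x=\sum_{i\in\pi_c}P_i(x)\alpha_i^x.\]
The right side is a nonempty proper subsum of (\ref{eq:sys}), so it is nonzero,
while its sum over $c$ is zero. Thus (\ref{eq:lin}) holds for all $x\in S_1$.

Lemma \ref{lem:key} now supplies $\beta=\gamma_c/\gamma_{c'}$, with $c\ne c'$, and
a point $x_0\in S_1$. We apply Lemma \ref{lem:field} to the set of those $x-x_0$,
$x\in S_1$, for which $\deg_F\beta^{x-x_0}\le D$. The result is a field $F'$ with
$[F':F]\le D^n$, and a subset $S_1'$ of $S_1$ such that $\beta^{x-x'}\in F'$ for
all $x,x'\in S_1'$. For $i\in\pi_c$ and $j\in\pi_{c'}$ we have
\[\alpha_i/\alpha_j=(\alpha_i/\gamma_c)\,\beta\,(\gamma_{c'}/\alpha_j).\]
So (\ref{eq:inv}) holds for $F'$ and $S_1'$ after $\pi_c$ and $\pi_{c'}$ have been
merged.

We reach $\cQ=\cP$ in at most $k-1$ steps. The last field has degree at most
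$D^{n(k-1)}\le D^{B^2}$. At the start of any step we have
$d=[F:\Q]\le D^{n(k-2)}$, and hence $2d^2D^{2n+3}\le D^{2B^2+2}$. Therefore
\[|S_1|/|S_1'|\le D^{1+(2B^2+2)(B+1)}\le D^{4B^3},\]
and the total loss is a factor of at most $D^{4B^4}$. This proves Theorem
\ref{th:desc} for algebraic data. $\Box$

\section{Examples}
\subsection{A determinant with three terms}
The proof of Lemma \ref{lem:key} is easy to follow for the equation
\[\alpha^x=a+b\,Q(x),\]
where $Q$ has integer coefficients, $\alpha$, $a$, $b$ are algebraic, and $a$ and
$b$ are linearly independent over $\Q$. For any three automorphisms, the matrix
\[\left(\begin{array}{ccc}
\sigma_1(\alpha)^x&\sigma_1(a)&\sigma_1(b)\\
\sigma_2(\alpha)^x&\sigma_2(a)&\sigma_2(b)\\
\sigma_3(\alpha)^x&\sigma_3(a)&\sigma_3(b)
\end{array}\right)\]
annihilates the column vector $(-1,1,Q(x))$. Expansion of its determinant along
the first column gives
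\[C_1\sigma_1(\alpha)^x+C_2\sigma_2(\alpha)^x+C_3\sigma_3(\alpha)^x=0.\]
We have $C_3\ne0$ unless $\sigma_1$ and $\sigma_2$ agree on $a/b$, so at least
half of all triples are good. For a good triple, a fixed proportion of the pairs
of solutions satisfy $\sigma_l(\alpha^{x-x'})=\sigma_{l'}(\alpha^{x-x'})$ for some
$l\ne l'$. But two random automorphisms agree on a number of degree $e$ with
probability $1/e$. So $\alpha^{x-x'}$ must often have small degree.

\subsection{Radicals}
Theorem \ref{th:desc} says nothing about the degrees of the $\alpha_i$
themselves, and it could not. If $\alpha=2^{1/j}$, the equation $\alpha^x=1+x/j$
has the two solutions $x=0$ and $x=j$. Here $\alpha$ has degree $j$, which is
arbitrary, while $\alpha^{x-x'}$ is rational. Every equation can be disguised in
this way, by extracting roots of its bases and rescaling its variables. The field
in Theorem \ref{th:desc} is unaffected by the disguise.

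\subsection{Passing to a subset}
For every $\alpha\in K^*$, the equation $\alpha^x=1+(\alpha-1)x$ has the solutions
$0$ and $1$. Since $\alpha$ may be transcendental, we cannot take $S'=S$ in
Theorem \ref{th:desc}.

\section{The general case of arbitrary fields}
Specialization is the usual way to reduce such problems to algebraic data. A
specialization may enlarge $G(\cP)$, so we apply it to Theorem \ref{th:desc}, in
which that group plays no part.

\begin{lemma}\label{lem:spec}
Let $A$ be a finitely generated $\Qbar$-subalgebra of $K$, let $g_1,\dots,g_e$ be
transcendental elements of $A$, and let $H>0$. There is a homomorphism
$\phi:A\to\Qbar$ of $\Qbar$-algebras such that every $\phi(g_l)$ has degree
greater than $H$ over $\Q$.
\end{lemma}

\noindent{\bf Proof: }The ring $A$ is the coordinate ring of an irreducible
affine variety $\mathcal X$ over $\Qbar$, and the homomorphisms in question are
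the evaluations at its points. We may suppose that $e\ge1$. The $g_l$ are
nonconstant functions on $\mathcal X$. As the characteristic is zero, there is a
smooth point at which all of their differentials are nonzero, and there is a
tangent vector $v$ at that point which is annihilated by none of them. Cut
$\mathcal X$ transversally by $\dim\mathcal X-1$ hyperplanes that pass through the
point and contain $v$. The component through the point is an irreducible curve
$\mathcal Y$, on which every $g_l$ is nonconstant.

Let $E$ be a number field over which $\mathcal Y$ and the $g_l$ are defined, and
let $t$ bound the sizes of the fibers of the $g_l$ on $\mathcal Y$. The conjugates
of a point $y\in\mathcal Y$ over $E(g_l(y))$ lie in one fiber of $g_l$. Hence
\[\deg_\Q g_l(y)\ge[E(g_l(y)):E]\ge[E(y):E]/t.\]
The function $g_1$ takes all but finitely many algebraic values on $\mathcal Y$,
so $[E(y):E]$ can be made as large as we please. $\Box$

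\medskip
To finish the proof of Theorem \ref{th:desc}, let $A$ be generated over $\Qbar$ by
the coefficients of the $P_i$, the coordinates of the $\alpha_i$ and their
inverses, and the inverses of all the nonzero subsums of (\ref{eq:sys}) at the
points of $S$. Let $g_1,\dots,g_e$ be those of the numbers
$(\alpha_i/\alpha_j)^{x-x'}$, with $x,x'\in S$, that are transcendental. Choose
$\phi$ by Lemma \ref{lem:spec}, with $H=D^{B^2}$.

The homomorphism $\phi$ preserves both the vanishing and the nonvanishing of the
subsums at the points of $S$. We may therefore apply the result of Section 2 to
$S$ and the specialized equation. It gives a subset $S'$ of the required size, and
a field $F$ of degree at most $H$ that contains
$\phi((\alpha_i/\alpha_j)^{x-x'})$ whenever $i\sim j$ and $x,x'\in S'$. By the
choice of $\phi$, none of these numbers $(\alpha_i/\alpha_j)^{x-x'}$ is one of the
$g_l$. So they are algebraic, $\phi$ fixes them, and they lie in $F$ themselves.
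$\Box$

\medskip
Theorem \ref{th:main} will now follow from the estimate of Schlickewei and Schmidt
\cite[Theorem 1]{ss}, which we restate.

\begin{theorem}\label{th:ss}
Suppose that the coefficients of the $P_i$ and the coordinates of the $\alpha_i$
lie in a number field of degree $d$, and that $G(\cP)=\{0\}$. Then
$|S(\cP)|\le2^{35B^3}d^{6B^2}$.
\end{theorem}

\noindent{\bf Proof of Theorem \ref{th:main}: }Write $G=G(\cP)$. Translation of
$x$ by an element of $G$ multiplies all of the terms in a block by the same
nonzero factor. Thus $S(\cP)$ is a union of cosets of $G$. If all blocks are
singletons then $G=\Z^n$, and there is nothing more to prove. Otherwise $k\ge2$.
Let $S$ be a finite subset of $S(\cP)$ whose points lie in different cosets of
$G$. We must bound $|S|$.

Take $S'$ as in Theorem \ref{th:desc}, and let $F$ be the field described there,
of degree $d\le D^{B^2}$. Then $S'$ lies in one coset of the group
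\[\Lambda=\{z\in\Z^n:\ (\alpha_i/\alpha_j)^z\in F\ \text{ whenever }i\sim j\},\]
which contains $G$. The quotient $\Lambda/G$ embeds in a product of copies of
$F^*$, and it can be generated by $n$ elements. The field $F$ contains at most
$2d^2$ roots of unity, so the torsion subgroup of $\Lambda/G$ has order at most
$(2d^2)^n$. By lifting a free complement of that subgroup, we obtain a lattice
$\Lambda_1\subseteq\Lambda$ such that
\[\Lambda_1\cap G=\{0\},\qquad[\Lambda:\Lambda_1+G]\le(2d^2)^n.\]
Some coset $x_1+\Lambda_1+G$ contains at least $|S'|/(2d^2)^n$ points of $S'$.
Moving each of these by an element of $G$, we get a set
\[S''\subseteq S(\cP)\cap(x_1+\Lambda_1),\qquad|S''|\ge|S'|/(2d^2)^n.\]
We will show that $|S''|\le2^{35B^3}d^{6B^2}$. This is clear if
$\Lambda_1=\{0\}$. Otherwise let $y\mapsto z(y)$ be an isomorphism from $\Z^{n'}$
onto $\Lambda_1$, where $1\le n'\le n$.

Discard the blocks that are singletons, which does not change $G$. For each
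remaining block $\pi$, let $\gamma_\pi$ be one of the $\alpha_i$ with $i\in\pi$.
For $i\in\pi$ define $\tilde\alpha_i\in(F^*)^{n'}$ by
$\tilde\alpha_i^{\,y}=(\alpha_i/\gamma_\pi)^{z(y)}$. The bases now lie in $F$, but
the coefficients may not. To repair this, let $\theta:K\to F$ be an $F$-linear
map, and let $\tilde P_i(Y)$ be the result of applying $\theta$ to the
coefficients of $\alpha_i^{x_1}P_i(x_1+z(Y))$. For $J\subseteq\pi$ and
$x=x_1+z(y)$ we have
\begin{equation}\label{eq:theta}
\sum_{i\in J}\tilde P_i(y)\,\tilde\alpha_i^{\,y}
=\theta\left(\gamma_\pi^{-z(y)}\sum_{i\in J}P_i(x)\alpha_i^x\right).
\end{equation}
As $x$ runs through $S''$, only finitely many arguments of $\theta$ occur in
(\ref{eq:theta}). Since $F$ is infinite, we can choose $\theta$ so that it sends
none of the nonzero ones to zero.

The points $y$ that correspond to $S''$ then solve the new system, block by
block, with no vanishing proper subsum. The new system is defined over $F$, its
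parameter $B$ is no larger than before, and its group is
$\{y:z(y)\in G\}=\{0\}$. Theorem \ref{th:ss} gives the asserted bound for $|S''|$.

Since $D\ge2^{35}$ and $B\ge2$, we conclude that
\[|S|\le D^{4B^4}(2d^2)^n\,2^{35B^3}d^{6B^2}\le D^{10B^4+3B^3+B}\le D^{12B^4}.\]
Finally, $B^4\le2\cdot4^B\le2m^2$ and $\log(8m)\le m$, so that
\[\log D^{12B^4}=108B^4m^5\log(8m)\le216\,m^8\le m^{12}=k^{12B}.\qquad\Box\]

\section{Subgroups of finite rank}
In this section we prove Theorem \ref{th:ml}. Let $\Sigma$ be a finite nonempty
subset of $V^\circ\cap\Gamma$. We will show that $|\Sigma|\le\exp(N^{13N})$.

We first replace $V$ by a hypersurface. Denote the additive coordinates by $Y$ and
the multiplicative ones by $W$. Let $M$ be the set of exponents $\mu$ of the
monomials $W^\mu$ of degree at most $\delta$. To a partition $\cP$ of $M$ we
attach the algebraic group
\[T(\cP)=\{w\in(K^*)^q:\ w^\mu=w^{\mu'}\ \text{ whenever }\mu\sim\mu'\},\]
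which acts by translation on the last $q$ coordinates. Let $I$ be the vector space
of polynomials of degree at most $\delta$ that vanish on $V$. If $v\in\Sigma$ and
$T(\cP)$ is infinite, then $vT(\cP)$ is not contained in $V$, because
$v\in V^\circ$. So the elements of $I$ that vanish on $vT(\cP)$ form a proper
subspace of $I$. There are finitely many of these subspaces, and we choose
\[g=\sum_{\mu\in M}g_\mu(Y)W^\mu\ \in I\]
outside all of them.

The group generated by $\Sigma$ has rank at most $r$. Its torsion subgroup is a
finite subgroup of $(K^*)^q$, and so can be generated by $q$ elements. Hence this
group is the image of a homomorphism $\psi$ defined on $\Z^n$, where $n=r+q$.
Write
\[\psi(x)=(\lambda(x),\eta_1^x,\dots,\eta_q^x),\]
where $\lambda$ is a vector of $p$ linear forms and $\eta_l\in(K^*)^n$. Then
\[g(\psi(x))=\sum_{\mu\in M}P_\mu(x)\alpha_\mu^x,\qquad
P_\mu(X)=g_\mu(\lambda(X)),\qquad\alpha_\mu=\eta_1^{\mu_1}\cdots\eta_q^{\mu_q}.\]
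This is a function of the form (\ref{eq:f}), with $\delta_\mu=\delta-|\mu|$. Its
parameters are $k=|M|\le N$ and
\[B=\sum_{\mu\in M}\binom{n+\delta-|\mu|}{n}=\binom{n+q+\delta}{\delta}=N.\]

Each $v\in\Sigma$ is $\psi(x)$ for some $x$, and this $x$ lies in $S(\cP)$ for
some partition $\cP$ of $M$. Equations (\ref{eq:sys}) then show that $g$ vanishes
on $vT(\cP)$. By the choice of $g$, the group $T(\cP)$ is finite. Thus there are
$q$ linearly independent differences $\mu-\mu'$ with $\mu\sim\mu'$. The order of
$T(\cP)$ is at most the absolute value of their determinant, which by Hadamard's
inequality is at most $(2\delta)^q$. This in turn is at most $N^N$, since
$N\ge2q+\delta$.

For such a partition, let $z\in G(\cP)$. The multiplicative part of $\psi(z)$ lies
in $T(\cP)$, so $\psi(jz)\in K^p\times\{1\}$ for some $j\ge1$. Our hypothesis on
$\Gamma$ gives $\lambda(jz)=0$, and hence $\lambda(z)=0$. This has two
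consequences. The polynomials $P_\mu$ are invariant under $G(\cP)$, so that
Theorem \ref{th:main} applies. Also, $\psi$ takes at most $|T(\cP)|$ values on
each coset of $G(\cP)$. There are at most $N^N$ partitions, and therefore
\[|\Sigma|\le N^N\cdot N^N\cdot\exp(N^{12N})\le\exp(N^{13N}).\qquad\Box\]

\section{More examples}
In what follows, $C$-finite sequences have nonzero roots and are indexed by all of
$\Z$. We will use the inequality $k^k\exp(k^{12B})\le\exp(k^{13B})$, which holds
for $k\ge2$, to sum the bound of Theorem \ref{th:main} over all partitions.

\subsection{Values of a function}
The following includes both the equation with which we began and the equation of
\cite{csz}.

\begin{corollary}\label{cor:val}
Let $f$ be as in (\ref{eq:f}), and suppose that for each $i$ the $n$ coordinates
of $\alpha_i$ are multiplicatively independent. Let $Q$ be a polynomial over $K$.
Then the number of $x\in\Z^n$ with $f(x)=Q(x)\ne0$ is at most
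$\exp((k+1)^{13B})$, where $B$ is computed for the $k+1$ terms of $f-Q$.
\end{corollary}

\noindent{\bf Proof: }A solution lies in some $S(\cP)$. The term $-Q(x)$, whose
base is $(1,\dots,1)$, is nonzero, so its block contains another term, say the
$i$th. Then $\alpha_i^z=1$ for all $z\in G(\cP)$, which forces $G(\cP)=\{0\}$.
$\Box$

\medskip
For instance, let $F_1,\dots,F_n$ be $C$-finite sequences such that every choice
of one root from each of them gives $n$ multiplicatively independent numbers.
Expanding the product into monomials in the roots, we see that for $c\ne0$ the
number of solutions of
\[F_1(x_1)F_2(x_2)\cdots F_n(x_n)=c\]
is bounded in terms of $n$ and the orders of the $F_i$ alone.

\subsection{Common values of two sequences}

\begin{corollary}
Let $u$ and $v$ be nonzero $C$-finite sequences over $K$ whose orders add up to
$t$. Suppose that $\rho$ and $\rho'$ are multiplicatively independent whenever
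$\rho$ is a root of $u$ and $\rho'$ is a root of $v$. Then there are at most
$\exp(t^{13t^2})$ pairs $(x_1,x_2)\in\Z^2$ with $u(x_1)=v(x_2)\ne0$.
\end{corollary}

\noindent{\bf Proof: }The function $u(x_1)-v(x_2)$ has the form (\ref{eq:f}), with
bases $(\rho,1)$ and $(1,\rho')$. A root of multiplicity $e$ contributes
$\binom{e+1}{2}\le e^2$ to the sum that defines $B$. So $2\le k\le t$ and
$B\le t^2$. Suppose that a solution lies in $S(\cP)$. Since $u(x_1)\ne0$, some
block of $\cP$ contains terms from both sequences. Every $z\in G(\cP)$ then
satisfies $\rho^{z_1}=(\rho')^{z_2}$ for some pair of roots, and so $z=0$. $\Box$

\subsection{One variable}
Let $n=1$, let the $P_i$ be nonzero, and suppose that no quotient
$\alpha_i/\alpha_j$ with $i\ne j$ is a root of unity. Then $G(\cP)=\{0\}$ for every
partition except the one into singletons, and that one accounts only for the
common zeros of the $P_i$. We thus recover the theorem of Schmidt \cite{s1}, that
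the number of zeros of a nondegenerate $C$-finite sequence is bounded in terms of
its order. The proof is short, but in this case the bound is weaker than that of
\cite{av2}.

\subsection{The limits of Theorem \ref{th:main}}
The invariance of the $P_i$ under $G(\cP)$ cannot be omitted. For the equation
$2^{x_1}-x_2=0$, with its two terms in one block, we have $G(\cP)=\{0\}\times\Z$,
and the solutions $(j,2^j)$ lie in infinitely many cosets.

Nor can the bound be replaced by a polynomial in $B$. The $n$ equations
\[2^{x_l}-(1+x_l)=0\qquad(1\le l\le n)\]
form a system (\ref{eq:sys}) with $G(\cP)=\{0\}$, $B=n(n+2)$, and
$S(\cP)=\{0,1\}^n$. So the best possible bound is at least of the order of
$2^{\sqrt B}$ for these values of $B$. Ours is doubly exponential, because the
determinant (\ref{eq:det}) can have exponentially many terms. We do not know
whether a singly exponential bound holds for all $n$.

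\end{document}
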